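\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\dd}{\mathbf d}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title[Ricci flow on three-manifolds]{Limits of the normalized Ricci flow on closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every blow-down limit of an immortal Ricci flow on a closed three-manifold, taken on the universal cover at arbitrary base points, is shown to be an expanding soliton from an explicit list. No diameter bound or symmetry is assumed. As a consequence, the sectional curvatures lie between $-(\frac12+o(1))/t$ and $(\frac14+o(1))/t$, as proposed by R.~Bamler. The main tool is a sharp second order estimate for flows with two commuting symmetries.
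\end{abstract}

\maketitle

\section{Introduction}\label{S_Intro}

If $g(t)$ is a Ricci flow defined for all $t\geq0$, then $h(\tau)=e^{-\tau}g(e^\tau)$ solves the normalized Ricci flow
\begin{equation}\label{eqn_flow}
\partial_\tau h=-2\Ric-h .
\end{equation}
On a surface this reads $\partial_\tau h=(-1-R)h$. Convergence to a hyperbolic metric was proved by Hamilton \cite{Ha} for closed surfaces of higher genus, by Ji, Mazzeo and Sesum \cite{JMS} for surfaces with cusps, and by Yin \cite{Yin} for a class of nonparabolic surfaces. Giesen and Topping \cite{GT} then treated all surfaces of hyperbolic type. In dimension two, therefore, the flow finds the uniformizing metric. This paper determines what it finds in dimension three.

Let $M$ be a closed three-manifold. By Perelman \cite{P2} and Bamler \cite{Ba}, a suitably performed Ricci flow with surgery on $M$ has finitely many surgeries, and what remains is an immortal flow with $\abs{\Rm}\leq C/t$. The constant $C$ is not explicit. The noncollapsed part of $(M,h(\tau))$ becomes hyperbolic. To see the collapsed part one passes to the universal cover $\tilde M$, and the expected limits are expanding solitons, that is, solutions of $2\Ric+h+\mathcal L_Vh=0$. Lott proved this for locally homogeneous flows \cite{L1}, for flows with diameter $O(\sqrt t)$ \cite{L2}, and recently for all flows on flat, Nil and Sol manifolds \cite{L3}. Lott and Sesum \cite{LS} studied flows with symmetry. All these results concern manifolds with a single geometric piece. In general the pieces are joined by long necks, and the limits along the necks have to be understood as well.

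The solitons we need have the form
\begin{equation*}
ds^2+a_1(s)^2dx_1^2+a_2(s)^2dx_2^2,\qquad \alpha=(a_1'/a_1,\ a_2'/a_2),
\end{equation*}
on $\Real^3$. The first family is
\begin{equation}\label{eqn_H}
\alpha\ \text{constant},\qquad \abs{\alpha}^2=\tfrac12 .
\end{equation}
These metrics are homogeneous, and they include $\Hyp^3$, $\Hyp^2\times\Real$ and Sol. The second family is
\begin{equation}\label{eqn_G}
\alpha=\tfrac1{\sqrt2}\tanh(\lambda s)\,\dd+\sqrt{\tfrac12-\lambda^2}\,\sech(\lambda s)\,\dd^\perp,\qquad 0<\lambda\leq\tfrac1{\sqrt2},
\end{equation}
where $\dd,\dd^\perp$ is an orthonormal basis of $\Real^2$.

Our main result is the following.

\begin{thm}\label{thm_main}
Let $g(t)$, $t\in[0,\infty)$, be a Ricci flow on a closed connected three-manifold $M$. For any $t_j\to\infty$ and $x_j\in\tilde M$, a subsequence of $(\tilde M,t_j^{-1}g(t_j),x_j)$ converges smoothly to an expanding soliton. The limit is flat $\Real^3$, the Nil soliton, one of the metrics \eqref{eqn_H}, or one of the metrics \eqref{eqn_G} with $\dd=(1,0)$ or $\dd=(1,1)/\sqrt2$.
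\end{thm}

Bamler \cite[Question 1.9]{Ba} asked whether $t\sec$ always lies asymptotically in $[-\frac12,\frac14]$, and $t\Ric$ in $[-\frac12,\frac16]$. Theorem \ref{thm_main} shows that three of these four bounds hold and that the fourth fails.

\begin{cor}\label{cor}
For every immortal Ricci flow on a closed three-manifold $M$, uniformly on $M$ as $t\to\infty$,
\begin{equation*}
-\tfrac12-o(1)\leq t\sec\leq\tfrac14+o(1),\qquad -\tfrac34-o(1)\leq t\Ric\leq\tfrac16+o(1).
\end{equation*}
If $M$ has a hyperbolic piece but is not hyperbolic, then $\liminf_{t\to\infty}\min_M t\Ric<-\frac12$.
\end{cor}

The constants $-\frac12$, $\frac14$ and $\frac16$ are attained by $\Hyp^2\times\Real$, Sol and Nil. The constant $-\frac34$ is attained by \eqref{eqn_G} with $\lambda=\frac12$ and $\dd=(1,1)/\sqrt2$. Inhomogeneous limits do occur (Remark \ref{rem_double}), but we do not determine which values of $\lambda$ arise.

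The proof starts from Bamler's description of the collapse. By \cite{L3} we may assume that $M$ is not finitely covered by a torus bundle over a circle. The statements are unchanged by passing to a finite cover. So we also assume that $M$ is oriented and that each of its Seifert pieces is an oriented circle bundle over an oriented surface; see \cite{AFW}. Then no Klein bottles or singular fibers occur in the collapse. We use \cite[Theorems 1.1 and 1.4]{Ba} in the following form.

\begin{thm}[Bamler]\label{thm_Bamler}
Under these assumptions, the curvature of $h(\tau)$ and its derivatives are bounded for $\tau\geq0$. Given $\tau_j\to\infty$ and $x_j$, a subsequence of $(\tilde M,h(\tau_j+\tau),x_j)$, with the action of $\pi_1(M)$, converges to a complete solution of \eqref{eqn_flow} on $M_\infty\times\Real$ with a closed group of isometries $\Gamma$. One of the following holds.
\begin{enumerate}
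\item[(i)] $M_\infty=\Hyp^3$, and $M_\infty/\Gamma$ is a hyperbolic piece of $M$.
\item[(ii)] The identity component of $\Gamma$ is a central $\Real$ acting freely. The quotient $\Sigma=M_\infty/\Gamma$ is an oriented surface with universal cover $M_\infty/\Real$, and its area is at most $A_0=A_0(M)$ at every time.
\item[(iii)] $\Gamma=\Real^2$ acts freely and $M_\infty/\Gamma$ is a line. The image of $x_j$ lies deep in a region $T^2\times I$, near incompressible fibers whose diameters tend to zero.
\end{enumerate}
\end{thm}

This is parts (a) and (e) of \cite[Theorem 1.4]{Ba} read in the limit. The fibers there are incompressible with bounded second fundamental form, so $\tilde M$ does not collapse, and the area bound is (e8). A limit of such limits is again one. Since a nonzero field $X$ in the Lie algebra of $\Gamma$ has no zeros, compactness gives
\begin{equation}\label{eqn_Killing}
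\abs{\nabla^mX}\leq C_m\abs X .
\end{equation}

A limit of type (ii) is a coupled Ricci flow on a complete surface of finite area. Using Lott's reduced expander entropy, we show that it is $\Hyp^2\times\Real$.

A limit of type (iii) is a curve moving in the space of flat metrics on a torus. Many eternal solutions of this kind are not solitons, so information from the whole neck is needed. We show that a neck forgets its initial data, and deduce from the behavior at its two ends that the limit curve is planar and convex. After adding one dimension, our second order estimate compares this curve with a solution of the curve shortening flow. It yields a monotone quantity analogous to the total curvature of a space curve \cite{Al}. The metrics \eqref{eqn_G} correspond to grim reapers.

The estimate and the resulting Liouville theorem are proved in Section \ref{S_Estimate}. Section \ref{S_Surface} treats limits of type (ii), and Section \ref{S_Neck} treats the necks. Theorem \ref{thm_main} and Corollary \ref{cor} are proved in the last section. Throughout, $\Box=\partial_\tau-\Delta$.

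\section{An estimate for flows with two symmetries}\label{S_Estimate}

Let $\mathcal P$ be the space of inner products on $\Real^2$, with the metric $\abs{\delta G}^2=\frac12\tr\big((G^{-1}\delta G)^2\big)$. Then $\mathcal P=\Real\times\Hyp^2$. The first coordinate is $\ell=\log\sqrt{\det G}$, the second is the conformal class, and this $\Hyp^2$ has curvature $-1$.

An $\Real^2$-invariant solution of \eqref{eqn_flow} can be written as $h=ds^2+e^{-\tau}G(s,\tau)$. The orbits have shape operator $\II=\frac12G^{-1}G_s$, so $\abs{G_s}^2=2\abs{\II}^2$. The scalar curvature is $-2\ell_{ss}-\ell_s^2-\abs\II^2$. Equation \eqref{eqn_flow} says that $G$, as a map from the three-manifold to $\mathcal P$, solves the harmonic map heat equation, and that $\partial_\tau ds=(\ell_{ss}+\abs\II^2-\frac12)ds$; see \cite{L2,LS}. We pull back by the flow of $-\nabla\ell$. Then $\Box=\partial_\tau-\partial_s^2$ on invariant functions, and
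\begin{equation}\label{eqn_curve}
G_\tau=\nabla_sG_s,\qquad \partial_\tau ds=-\tfrac12(1-\abs{G_s}^2)\,ds .
\end{equation}
Consequently
\begin{equation}\label{eqn_energy}
\Box\abs{G_s}^2=\abs{G_s}^2(1-\abs{G_s}^2)-2\abs{\nabla_sG_s}^2 .
\end{equation}

We call a solution \emph{eternal} if it is complete, is defined for all $\tau\in\Real$, and $G_s$ is bounded with all its derivatives. Space-time translates of an eternal solution subconverge, so a bounded geometric quantity attains its supremum on some limit. In this way \eqref{eqn_energy} gives the bound $\abs{G_s}\leq1$ of \cite{LS}. Set
\begin{equation*}
z=\sqrt{1-\abs{G_s}^2}.
\end{equation*}
If $z$ vanishes at one point, then the strong maximum principle and forward uniqueness show that $z\equiv0$ and that $G$ is a static geodesic.

We call a solution \emph{diagonal} if it takes values in a flat $\Real\times(\text{geodesic})$ of $\mathcal P$. In a suitable basis $G=\mathrm{diag}(e^{\sqrt2Y_1},e^{\sqrt2Y_2})$, where $Y$ is a Euclidean coordinate on the flat. The vector $W=Y_s=\sqrt2\,\alpha$ satisfies
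\begin{equation}\label{eqn_W}
\Box W=\tfrac12z^2W .
\end{equation}
A \emph{hill} of a function $y$ is a triple $s_1<s_2<s_3$ for which $y(s_2)-\max(y(s_1),y(s_3))$ is positive. This number is its \emph{height}. A \emph{valley} is a hill of $-y$.

This section is devoted to the following theorem.

\begin{thm}\label{thm_Liouville}
Suppose that a diagonal eternal solution has the following properties at every time.
\begin{enumerate}
\item[(A)] For a fixed unit vector $\dd$ and every $n$ with $n\cdot\dd>0$, the function $n\cdot Y$ has no hill.
\item[(B)] For fixed $J,c>0$, the image under $Y$ of each interval of length $J$ has diameter at least $c$.
\end{enumerate}
Then every time slice has the form \eqref{eqn_H}, or the form \eqref{eqn_G} with this $\dd$.
\end{thm}

Assume $z>0$, and define
\begin{equation*}
T=(W,z)\in S^2,\qquad \kappa=T_s,\qquad Q=\tfrac12z^2-\abs\kappa^2 .
\end{equation*}
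Thus $T$ is the unit tangent, and $\kappa$ the curvature, of a lift of $Y$ to $\Real^3$. The estimate is as follows.

\begin{lem}\label{lem_Harnack}
Every diagonal eternal solution with $z>0$ satisfies $Q\geq0$. If $Q\equiv0$, then every time slice has the form \eqref{eqn_G}.
\end{lem}

\begin{proof}
Let $e=(0,0,1)$. By \eqref{eqn_energy} and \eqref{eqn_W},
\begin{equation}\label{eqn_T}
\Box T=\tfrac12z^2T-\frac Qz\,e .
\end{equation}
Since $[\partial_\tau,\partial_s]=\frac12z^2\partial_s$, we get $\Box\kappa=z^2\kappa+zz_sT-(Q/z)_se$. Write $\kappa_s=-\abs\kappa^2T+\kappa_s^\perp$. Then
\begin{align*}
\Box\abs\kappa^2&=2z^2\abs\kappa^2-2z_s(Q/z)_s-2\abs\kappa^4-2|\kappa_s^\perp|^2,\\
\Box(\tfrac12z^2)&=\tfrac12z^4-Q-z_s^2 .
\end{align*}
Subtracting,
\begin{equation}\label{eqn_Q}
\Box Q=2Q^2-Q+2|\kappa_s^\perp|^2-z_s^2+2z_s(Q/z)_s .
\end{equation}

Because $z^2$ is nonnegative, $z_s^2\leq C\sup(z^2+\abs{(z^2)_{ss}})$, the supremum being over a unit interval about the point. Hence $Q$ is bounded. Moreover $Q\to0$ along any sequence of points where $z\to0$, since the corresponding limits have $z\equiv0$.

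Suppose $\inf Q<0$. Passing to a limit, we may assume that the infimum is attained at a point where $z>0$. Put $\beta^2=2\abs\kappa^2/z^2$. At that point $Q_s=0$, that is, $zz_s=2\kappa\cdot\kappa_s^\perp$. So
\begin{equation*}
2|\kappa_s^\perp|^2\geq\beta^{-2}z_s^2,\qquad 2z_s(Q/z)_s=(\beta^2-1)z_s^2 .
\end{equation*}
Now \eqref{eqn_Q} gives $\Box Q\geq-Q+(\beta-\beta^{-1})^2z_s^2>0$, which is impossible at a minimum.

If $Q\equiv0$, then $\abs\kappa=z/\sqrt2$, and \eqref{eqn_Q} gives $|\kappa_s^\perp|^2=(\abs\kappa_s)^2$. So the torsion vanishes and $T$ runs along a great circle. Write $T=\sin\phi\,\dd+\cos\phi\,\mathbf b$ with $\dd$ horizontal, $\phi_s>0$, and $\mathbf b\cdot e=\sqrt2\lambda\in(0,1]$. Then $\phi_s=z/\sqrt2=\lambda\cos\phi$. After a translation $\sin\phi=\tanh\lambda s$, which is \eqref{eqn_G}.
\end{proof}

In particular,
\begin{equation}\label{eqn_zs}
z_s^2\leq(1-z^2)\abs\kappa^2\leq\tfrac12z^2(1-z^2).
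\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_Liouville}]
If $z\equiv0$ we have \eqref{eqn_H}, so assume $z>0$. Properties (A) and (B) pass to limits of translates.

Write $W=v\,\dd+q\,\dd^\perp$. By (A) and continuity in $n$, the function $\dd^\perp\cdot Y$ has neither hills nor valleys. So $q$ does not change sign on any time slice. By \eqref{eqn_W} and the strong maximum principle, we may choose $\dd^\perp$ so that either $q>0$ everywhere or $q\equiv0$. In the first case (A) says that $v/q$ is nondecreasing in $s$. In the second, $v$ can change sign only from negative to positive. In both cases
\begin{equation*}
W=\abs W(\sin\theta\,\dd+\cos\theta\,\dd^\perp),
\end{equation*}
where $\theta\in[-\frac\pi2,\frac\pi2]$ is nondecreasing in $s$.

(1) \emph{If $\theta$ varies sufficiently little on a sufficiently long interval, then $z$ is as small as we like on a large space-time ball about its midpoint.}

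By compactness it suffices to prove that $z\equiv0$ if $W$ has constant direction at time $0$. We claim that it then has the same direction at all earlier times. If $q>0$, this follows from the strong maximum principle for $(v/q)_s\geq0$. If $q\equiv0$, then (B) shows that $\dd\cdot Y\to-\infty$ at one end. This remains true at all times because $Y_\tau$ is bounded, and then (A) makes $\dd\cdot Y$ monotone.

So $\Box\abs W=\frac12z^2\abs W$ for $\tau\leq0$. Pass to a limit on which the infimum of $\abs W$ over $\tau\leq0$ is attained. At the minimum point $z=0$ or $W=0$. In the latter case the strong maximum principle gives $W=0$ on the whole slice, contrary to (B). Thus $\inf\abs W=1$.

(2) \emph{The function $Z(\tau)=\int z\,ds$ is bounded.}

Where $z\leq\frac12$, \eqref{eqn_zs} gives $2\abs{W_s}^2\leq2\theta_s^2+z^4$. So \eqref{eqn_energy} gives
\begin{equation}\label{eqn_z2}
\Box z^2+\tfrac12z^2\leq2\theta_s^2 .
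\end{equation}
In the same region $\Box\theta=2(\log\abs W)_s\theta_s$. Hence $\theta_s\geq0$ solves a linear parabolic equation with bounded coefficients there.

Fix $\tau$. For each integer $k\geq0$, cut $\Real\times[\tau-k-1,\tau-k]$ into cells $I$ of unit length at time $\tau-k$. Let $b_I$ be the variation of $\theta$, at time $\tau-k+1$, on a neighborhood of $I$ of large fixed radius. For each $k$ we have $\sum_Ib_I\leq C$. Moreover,
\begin{equation*}
\Box z^2+\tfrac12z^2\leq Cb_I^2\quad\text{on } I .
\end{equation*}
If $b_I$ is small, this follows from (1), \eqref{eqn_z2} and the Harnack inequality for $\theta_s$. Otherwise it holds because the left side is bounded.

Let $\sigma$ be the signed distance from a point $x$ at time $\tau$. At a time $\tau'\leq\tau$ we have $\sigma_s=e^{-U}$, where $U=\frac12\int_{\tau'}^\tau z^2$. By \eqref{eqn_zs}, $\abs{\sigma_{ss}}\leq\sqrt2\,Ue^{-U}\leq1$. So the maximum principle applies to $z^2e^{-2c(\tau-\tau')}/\cosh(2c\sigma)$ for a small $c>0$. It gives
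\begin{equation*}
z(x,\tau)\leq C\sum_k\sum_Ie^{-ck-c\dist_\tau(x,I)}\,b_I .
\end{equation*}
Integrating in $x$ gives $Z\leq C$.

(3) By \eqref{eqn_T}, $\partial_\tau(z\,ds)=(z_{ss}-Q/z)\,ds$. Here $\abs{z_s}\leq z$ and $0\leq Q/z\leq z$, so
\begin{equation}\label{eqn_Z}
Z'=-\int\frac Qz\,ds\leq0 .
\end{equation}
As $s\to\pm\infty$ we have $z\to0$, and hence $W_\tau\to0$ locally uniformly in time. So $\Theta=\theta(+\infty)-\theta(-\infty)\in[0,\pi]$ does not depend on time. It is the angle between the two limits of $T$. By Lemma \ref{lem_Harnack},
\begin{equation}\label{eqn_lower}
Z\geq\sqrt2\int\abs\kappa ds\geq\sqrt2\,\Theta .
\end{equation}

(4) \emph{$Z\to\sqrt2\,\Theta$ as $\tau\to-\infty$.}

By (2) and \eqref{eqn_Z}, $Q/z$ is integrable over space-time. Choose $\tau_j\to-\infty$ at which $\int Q/z\,ds\to0$. Any limit of translates based at time $\tau_j$ has $z\equiv0$ or $Q\equiv0$. In the second case it has the form \eqref{eqn_G}, on which $\int z\,ds=\sqrt2\pi$ and $W$ turns through the angle $\pi$.

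The total variation of $\theta$ is at most $\pi$. So, after passing to a subsequence, there are intervals $I_j$, possibly empty, such that
\begin{equation*}
\int_{I_j}z\,ds=\sqrt2\operatorname{var}_{I_j}\theta+o(1),
\end{equation*}
and $z\to0$ uniformly on bounded space-time neighborhoods of $\Omega_j=\Real\setminus I_j$. On $\Omega_j$,
\begin{equation*}
z\leq\sqrt2\abs\kappa+2Q/z\leq\sqrt2\,\theta_s+C\abs{z_s}+2Q/z .
\end{equation*}
It remains to prove that $\int_{\Omega_j}\abs{z_s}ds\to0$.

Apply Duhamel's formula on $[\tau_j-L,\tau_j]$ to the equation $(\Box-\frac12z^2)z=-Q/z$. The operator has bounded smooth coefficients, so its fundamental solution and the gradient of that solution satisfy Gaussian bounds. Near $\Omega_j$ the operator converges to the Euclidean heat operator. Therefore
\begin{equation*}
\int_{\Omega_j}\abs{z_s}ds\leq\Big(\frac C{\sqrt L}+o(1)\Big)\sup Z+C_L\int_{\tau_j-L}^{\tau_j}\frac{\|Q/z\|_{L^1}}{\sqrt{\tau_j-\tau}}\,d\tau .
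\end{equation*}
The last term tends to zero, because $\|Q/z\|_{L^1}$ is bounded and integrable in time. Letting $j\to\infty$ and then $L\to\infty$ proves (4).

By (3) and (4), $Z$ is constant. So $Q\equiv0$, and Lemma \ref{lem_Harnack} gives \eqref{eqn_G}. Property (A) forces the vector $\dd$ in \eqref{eqn_G} to be the given one.
\end{proof}

\section{Flows over surfaces of finite area}\label{S_Surface}

\begin{thm}\label{thm_surface}
In a limit of type {\rm(ii)}, $\Sigma$ has scalar curvature $-1$ and $M_\infty$ is the Riemannian product $\tilde\Sigma\times\Real$, at every time.
\end{thm}

\begin{rem}
The functional $\mathcal W$ below is Lott's reduction \cite{L2} of the expander entropy of Feldman, Ilmanen and Ni \cite{FIN}. For warped products over closed surfaces, the inequality for $E$ is due to Lott and Sesum \cite{LS}.
\end{rem}

\begin{proof}
Let $X$ generate the central $\Real$, and write $\abs X=e^{u-\tau/2}$. Let $\vartheta$ be the connection form, and define $w$ by $\abs X d\vartheta=w\,dA$. In this proof $g$, $R$ and $\Delta$ refer to $\Sigma$. The scalar curvature of $h$ and its Ricci curvature in the unit vertical direction are
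\begin{equation*}
R_h=R-2\Delta u-2\abs{\nabla u}^2-\tfrac12w^2,\qquad \Ric_{33}=-\Delta u-\abs{\nabla u}^2+\tfrac12w^2 .
\end{equation*}
After pulling back by the flow of $-\nabla u$, equation \eqref{eqn_flow} gives (see \cite[Section 4]{L2})
\begin{equation*}
\partial_\tau g=(-1-R+w^2)g+2\,du\otimes du,\qquad \partial_\tau u=\Delta u-\tfrac12w^2 .
\end{equation*}
By \eqref{eqn_Killing}, $\nabla u$, $w$ and $R$ are bounded with all derivatives. Since $\Sigma$ is complete with finite area, we may integrate by parts.

Let $A$ be the area, $E=\int\abs{\nabla u}^2dA$ and $\bar A=-\int R\,dA$. The variation of $R\,dA$ is a divergence, so $\bar A$ is constant. Direct computation gives
\begin{align}
A'&=\bar A-A+E+\int w^2,\label{eqn_A}\\
E'&=\int\big(-\abs{\nabla u}^4-2(\Delta u)^2+w^2\Delta u\big)\leq-\frac{E^2}{A_0}+C\int w^2 .\label{eqn_E}
\end{align}

For a Lipschitz function $\rho>0$ with $\log\rho$ bounded, set
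\begin{equation*}
F=\int\Big(\frac{\abs{\nabla\rho}^2}\rho+\big(R-\abs{\nabla u}^2-\tfrac12w^2\big)\rho\Big),\qquad N=\int\rho\log\rho,\qquad \mathcal W=F+N .
\end{equation*}
Let $\mu(\tau)=\inf_\rho\mathcal W$, with no constraint on the mass $m=\int\rho$. Then $\abs\mu\leq CA_0$. For suitable fixed $0<c_1<c_2$, truncating $\rho$ to $[c_1,c_2]$ does not increase $\mathcal W$. So we may take the infimum over functions with values in $[c_1,c_2]$, and by smoothing we may assume their derivatives are bounded.

Evolve such a $\rho$ backwards by $\partial_\tau(\rho\,dA)=-\Delta\rho\,dA$. Then $m$ is constant, and
\begin{equation}\label{eqn_N}
N'=F+m-\tfrac12\int w^2\rho .
\end{equation}
In the original gauge, $e^{-f}=\rho/\abs X$ solves the conjugate heat equation of $h$, and $F=\int(\abs{\nabla f}^2+R_h)\rho$. Put $B=\Ric_h+\nabla^2_hf$. Perelman's formula \cite{P1} is local up to a divergence, and so it gives $F'=F+2\int\abs B^2\rho$. Integration by parts gives $\int(\tr B)\rho=F$ and $\int B_{33}\rho=\frac12\int w^2\rho$. Regarding $g$ as a horizontal tensor, we obtain
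\begin{equation*}
\mathcal W'=2\int\abs{B+\tfrac12g}^2\rho+\tfrac12\int w^2\rho .
\end{equation*}

Thus $\mu$ is nondecreasing. Since $\rho$ keeps a uniform positive lower bound for a unit of time, we also have $\mu(\tau)-\mu(\tau-1)\geq c\int_{\tau-1}^\tau\int w^2$. So $w^2$ is integrable over $\Sigma\times\Real$. As $E$ is bounded, \eqref{eqn_E} gives $\int E^2d\tau<\infty$. As $A$ is bounded, \eqref{eqn_A} now gives
\begin{equation}\label{eqn_past}
A(\tau)\to\bar A\quad\text{as }\tau\to-\infty .
\end{equation}

At all times before $\tau$, \eqref{eqn_N} and the monotonicity of $\mathcal W$ give $N'+N\leq\mathcal W(\tau)+m$. By the maximum principle, $\abs N$ grows at most linearly backwards in time. Hence $N(\tau)\leq\mathcal W(\tau)+m$, that is,
\begin{equation*}
\mathcal W(\tau)\geq\int(\rho\log\rho-\rho)\geq-A(\tau).
\end{equation*}
So $\mu\geq-A$. By \eqref{eqn_past} and monotonicity, $\mu\geq-\bar A$ at all times.

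On the other hand, $\rho=1$ gives $\mathcal W=-\bar A-E-\frac12\int w^2$. We conclude that $\nabla u=0$, that $w=0$, and that $\rho=1$ is a minimizer. Its Euler--Lagrange equation is $R+1=0$.
\end{proof}

\section{Heat equations on the necks}\label{S_Neck}

The aim of this section is the following theorem.

\begin{thm}\label{thm_neck}
A limit of type {\rm(iii)} is diagonal and satisfies {\rm(A)} and {\rm(B)}. If it has the form \eqref{eqn_G}, then $\dd=(1,0)$ or $\dd=(1,1)/\sqrt2$, up to exchanging $x_1$ and $x_2$.
\end{thm}

A neck is only approximately symmetric, and we must follow it for unbounded time. We first show that the errors do not accumulate.

Let $r(x,\tau)$ be the least number such that the loops at $x$ of length at most $r$ generate a noncyclic subgroup of $\pi_1(M)$. Limits of type (iii) arise exactly when $r\to0$. Let $\mathcal N=\{r<r_*,\ \tau>\tau_*\}$, with $r_*$ small and $\tau_*$ large. On $\mathcal N$ the short loops generate a locally constant group $\Lambda\cong\mathbb Z^2$, the fundamental group of the collapsing tori. We now regard $\mathcal P$ as the space of inner products on $\Lambda\otimes\Real$.

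\begin{lem}\label{lem_G}
There is a smooth field $G$ of inner products on $\Lambda\otimes\Real$ over $\mathcal N$ with the following property. On a lifted space-time ball of fixed radius about any point, $(h,G)$ is within $C_mr^{1/2}$ in $C^m$ of a pair $(h',G')$, where $h'$ is an $\Real^2$-invariant family of metrics and $e^{-\tau}G'$ is its restriction to the orbits. For $\gamma\in\Lambda$ of length $O(r)$,
\begin{equation}\label{eqn_disp}
\dist_\tau(x,\gamma x)^2=(1+O(r))\,e^{-\tau}G(\gamma,\gamma).
\end{equation}
\end{lem}

\begin{proof}
Let $\gamma_1,\gamma_2$ be a shortest basis of $\Lambda$ at the point, with lengths $r_1\leq r_2=r$. In normal coordinates put $Z_i=(\gamma_i-\mathrm{id})/r_i$.

Along any sequence with $r\to0$ and $\tau\to\infty$, the fields $(\gamma_i-\mathrm{id})/\|\gamma_i-\mathrm{id}\|_{C^1}$ subconverge smoothly to nonzero Killing fields. Their flows are limits of powers of $\gamma_i$, so they lie in the Lie algebra of $\Gamma$. By \eqref{eqn_Killing}, the $Z_i$ are therefore bounded in every $C^m$. They are uniformly independent, since otherwise some $\gamma_2\gamma_1^k$ would be shorter than $\gamma_2$.

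Taylor expansion of $\gamma_i^*h=h$ and $\gamma_1\gamma_2=\gamma_2\gamma_1$ gives $\mathcal L_{Z_i}h=O(r)$ and $[Z_1,Z_2]=O(r)$ in every $C^m$. Define coordinates by flowing a transversal curve along $Z_2$ and then along $Z_1$. Freezing the coefficients of $h(\tau)$ on that curve gives $h'$, with $h-h'=O(r)$. Identifying $\gamma_i$ with $r_i\partial_i$ defines $G'$, which satisfies \eqref{eqn_disp}.

By \eqref{eqn_disp}, the forms $G'$ on overlapping balls agree up to a factor $1+O(r)$. By interpolation they agree up to $O(r^{1/2})$ in $C^m$. We glue them with a partition of unity having bounded derivatives.
\end{proof}

For $\xi\neq0$ in the dual lattice $\Lambda^*$, define
\begin{equation*}
f_\xi=-\tfrac12\log G^{-1}(\xi,\xi)-\tfrac\tau2,\qquad \omega=\Big(\sum_{\xi\neq0}e^{4f_\xi}\Big)^{1/4}.
\end{equation*}
The functions $\omega$, $\max_\xi e^{f_\xi}$ and $r$ are all comparable to the diameter of the torus, and $\log\omega$ has bounded derivatives. Let $K_0=e^{\tau-\ell}$, which is approximately the reciprocal of the area of the torus. Let $\Box^*=-\partial_\tau-\Delta+R_h+\frac32$ be the conjugate heat operator. Lemma \ref{lem_G} and the formulas of Section \ref{S_Estimate} give
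\begin{align}
\abs{\partial_\tau G-\Delta G}&\leq C\omega^{1/2},\label{eqn_aG}\\
\Box\abs{\nabla G}^2&\leq\abs{\nabla G}^2(1-\abs{\nabla G}^2)+C\omega^{1/2},\label{eqn_ae}\\
\Box^*K_0&\geq\big(\tfrac12(1-\abs{\nabla G}^2)-C\omega^{1/2}\big)K_0 .\label{eqn_aK}
\end{align}
Here $\Delta G$ is the tension field.

\begin{lem}\label{lem_barrier}
If $r_*$ is small and $\tau_*$ is large, there are $p\in(0,\frac12]$ and a function $\psi$ on $\mathcal N$, comparable to $\omega^p$, such that $\Box\psi\leq-\omega^p$ in the barrier sense. Moreover,
\begin{equation}\label{eqn_K0}
\Box^*K_0\geq-\mathcal EK_0,\qquad \mathcal E=C(\omega^p+e^{-\tau/2}).
\end{equation}
\end{lem}

\begin{proof}
Consider first a limit of type (iii) and any real covector $\xi\neq0$. In an orthonormal frame of the orbit whose first vector is dual to the direction of $\xi$, \eqref{eqn_curve} gives
\begin{equation*}
\Box f_\xi=2\,\II_{12}^2-\tfrac12,\qquad \partial_sf_\xi=\II_{11}.
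\end{equation*}
Since $\abs\II^2\leq\frac12$, we have $\Box f_\xi\leq0$. At a point of equality, $\partial_sf_\xi=0$ and $z=0$. Then $G$ is static, so $\partial_s^2f_\xi=-\frac12$ and $\Box\abs{\nabla f_\xi}^2=-\frac12$ at that point.

The pointed limits, together with the directions $\xi$, form a compact set. So there are $\delta,c>0$ with $\Box(f_\xi+\delta\abs{\nabla f_\xi}^2)\leq-2c$ on all of them. The same quantity is then at most $-c$ on $\mathcal N$. For small $p$, we take $\psi$ to be a large multiple of $\max_\xi\exp\big(p(f_\xi+\delta\abs{\nabla f_\xi}^2)\big)$.

For small $p$ we also have $\abs{\Box\omega^p}\leq\frac12\omega^p$. Then \eqref{eqn_ae} and the maximum principle on $\mathcal N$ give $\abs{\nabla G}^2\leq1+C(\omega^p+e^{-\tau/2})$. Now \eqref{eqn_K0} follows from \eqref{eqn_aK}.
\end{proof}

Next we describe the ends of the necks. Fix a small $\omega_0$ and put $\varepsilon=\omega_0^p$. Constants written $C$ do not depend on $\omega_0$. A \emph{neck} at time $\tau$ is a component of $\{\omega\leq\omega_0\}$ on which $\min\omega\leq\omega_0/2$.

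Where $\omega$ is comparable to $\omega_0$ and $\tau$ is large, the flow is close to a limit of type (i) or (ii). By Theorem \ref{thm_surface} and \eqref{eqn_disp}, $G$ is there within $C\varepsilon$ in $C^2$ of one of two models, with $s$ increasing outwards.
\begin{itemize}
\item In a cusp of a hyperbolic piece, $G=e^{\tau+s}G_0$, and $\omega$ is proportional to $e^{s/2}$.
\item Over a cusp or collar of a hyperbolic surface, $G=\mathrm{diag}(e^\tau a^2,1)$ in a suitable basis. Here $a$ is $e^{s/\sqrt2}$ or $\cosh(s/\sqrt2)$, and $\omega$ is proportional to $a$.
\end{itemize}
It follows that for $\tau\geq\tau_0(\omega_0)$ a neck is a product $T^2\times I$, and its two boundary tori are regular level sets of $\omega$. They move smoothly, and necks neither merge nor split.

By continuity, each of the two ends keeps its type. At a hyperbolic end, the conformal class of $G$ stays within $C\varepsilon$ of a fixed point $p_\pm\in\Hyp^2$, the marked shape of the cusp. At a Seifert end, the class of the fiber determines a fixed point $p_\pm\in\partial\Hyp^2$. Up to an error $C\varepsilon$, the boundary value of $G$ moves in $\Real\times\Hyp^2$ with velocity
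\begin{equation}\label{eqn_velocity}
(1,0)\ \text{ at a hyperbolic end},\qquad (\tfrac12,\tfrac12\nu)\ \text{ at a Seifert end},
\end{equation}
where $\nu$ is the unit vector pointing towards $p_\pm$.

Now let $(x_j,\tau_j)$ have a limit of type (iii). Follow the neck $N_j(\tau)$ containing $x_j$ backwards, until time $\tau_0$ or until $\min\omega=\omega_0/2$. Call this time $\sigma_j$. Since $\omega(x_j,\tau_j)\to0$, we have $\tau_j-\sigma_j\to\infty$, and the neck persists for longer and longer times after $\tau_j$. Passing to a subsequence, and increasing the $\sigma_j$ if they are bounded, we are in one of two cases.
\begin{enumerate}
\item[(a)] $\sigma_j$ and $N_j$ do not depend on $j$, and the neck exists for all later times.
\item[(b)] $\sigma_j\to\infty$, and $N_j(\sigma_j+\tau)$ collapses along circles to a static compact hyperbolic collar. In this case $p_+=p_-$.
\end{enumerate}
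In both cases $N_j(\sigma_j+L)$ has bounded length for each fixed $L$. We say that a property holds \emph{eventually} if it holds whenever $j$ and $\tau-\sigma_j$ are both large.

The next lemma says that a neck forgets its initial data.

\begin{lem}\label{lem_exit}
Fix $L\geq0$. Let $\varphi_j$ solve $\Box\varphi_j=0$ on $N_j$, with value $1$ at time $\sigma_j+L$ and value $0$ on the boundary. For every $\delta>0$, eventually $\varphi_j\leq\delta$.
\end{lem}

\begin{proof}
The supremum of $\varphi_j$ is nonincreasing. In case (b), $\varphi_j$ converges to a solution of the Dirichlet heat equation on a fixed compact collar, and this solution decays to zero.

Suppose the lemma fails in case (a). Take the Dirichlet conjugate heat kernels based at later and later points where $\varphi>\delta$. They subconverge to a solution $K\geq0$ of $\Box^*K=0$, defined for all $\tau\geq\sigma:=\sigma_j+L$. It vanishes on the boundary, has mass at most $1$, and has positive mass at time $\sigma$. Since $\psi$ is bounded and $\Box\psi\leq-\omega^p$,
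\begin{equation}\label{eqn_sum}
\int_\sigma^\infty\!\!\int\mathcal EK\,dV\,d\tau<\infty .
\end{equation}

Put $\rho=K/K_0$ and $dm=K_0\,dV$. The measure $m$ is comparable to length along the neck. For convex $\Psi$ with $\Psi(0)=\Psi'(0)=0$, \eqref{eqn_K0} gives
\begin{equation}\label{eqn_Nash}
-\frac d{d\tau}\int\Psi(\rho)\,dm\leq-\int\Psi''(\rho)\abs{\nabla\rho}^2dm+\int\mathcal E\,\big(\rho\Psi'(\rho)-\Psi(\rho)\big)\,dm .
\end{equation}
Taking $\Psi=\rho-\log(1+\rho)$ shows that $\iint(1+\rho)^{-2}\abs{\nabla\rho}^2dm\,d\tau<\infty$.

Since $\int\rho\,dm\leq1$, interior estimates on $\tilde M$ bound $\rho$ and its derivatives away from the boundary. So along any sequence of points with $\tau\to\infty$ and $\omega\to0$, the function $\rho$ subconverges to a constant on a line. This constant is integrable, hence zero.

Therefore, for each $\eta>0$ and all large $\tau$, the set $\{\rho>\eta\}$ lies in $\{\omega\geq c(\eta)\}$. By \eqref{eqn_sum}, $\int(\rho-\eta)_+dm\to0$ along a sequence of times. Now \eqref{eqn_Nash} with $\Psi=(\rho-\eta)_+$ gives
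\begin{equation*}
\int(\rho-\eta)_+dm\,\Big|_{\tau=\sigma}\leq\int_\sigma^\infty\!\!\int\mathcal E\min(\rho,\eta)\,dm\,d\tau .
\end{equation*}
As $\eta\to0$, the right side tends to zero by \eqref{eqn_sum} and dominated convergence. So $K$ has zero mass at time $\sigma$, a contradiction.
\end{proof}

Lemmas \ref{lem_barrier} and \ref{lem_exit} combine to give the following maximum principle.

\begin{cor}\label{cor_max}
Let $F_j$ be functions on $N_j$, for $\tau\geq\sigma_j+L$, that are uniformly bounded above at the initial time. Suppose that $F_j\leq b$ on the boundary, and that $\Box F_j\leq C\omega^{1/2}$ wherever $F_j>b$. Then eventually $F_j\leq b+C\varepsilon$.
\end{cor}

\begin{proof}
Compare $F_j+C\psi$ with $b+C\sup\psi$ plus a large multiple of $\varphi_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_neck}]
(1) \emph{The neck approaches a flat.} Choose a geodesic of $\Hyp^2$ whose closure contains $p_+$ and $p_-$. If $p_+=p_-$ lies at infinity, choose it through one of the conformal classes at time $\sigma_j$. Let $D$ be the distance to this geodesic, regarded as a function on the neck.

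At a hyperbolic end, $D\leq C\varepsilon$. At a Seifert end, \eqref{eqn_velocity} gives $(\sinh D)'\leq-\frac14\sinh D+C\varepsilon$, so the same bound holds there eventually. The function $D$ is convex and $1$-Lipschitz on $\mathcal P$. By \eqref{eqn_aG} and Corollary \ref{cor_max}, eventually $D\leq C\varepsilon$ on the whole neck. Increasing $\sigma_j$ by a constant, we assume this for all $\tau\geq\sigma_j$.

Let $Y\in\Real^2$ be the nearest point projection of $G$ to the flat $\Real\times(\text{geodesic})$, translated so that $Y$ is uniformly bounded at time $\sigma_j$. By \eqref{eqn_velocity}, its boundary values move with velocities within $C\varepsilon$ of constant vectors $\dd_\pm$. In the diagonal coordinates of Section \ref{S_Estimate}, each of these is a positive multiple of $(1,1)$, $(1,0)$ or $(0,1)$.

Let $y=n\cdot Y$, with $n$ a unit vector. In Fermi coordinates $dD^2+\cosh^2\!D\,d\zeta^2$ on $\Hyp^2$,
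\begin{equation*}
\nabla^2\cosh D=\cosh D\,(dD^2+\sinh^2\!D\,d\zeta^2),\qquad \nabla^2\zeta=-2\tanh D\,dD\,d\zeta .
\end{equation*}
So $\cosh D\pm y$ are convex on $\mathcal P$. Hence both functions
\begin{equation}\label{eqn_sub}
\pm y+\cosh D-1+C\psi
\end{equation}
are strict subsolutions of the heat equation, and they lie within $C\varepsilon$ of $\pm y$.

Suppose $n\cdot\dd_\pm>C\varepsilon$ for both signs. Then the boundary values of $y$ tend to infinity. Applying Corollary \ref{cor_max} to $-y+\cosh D-1$ with larger and larger $L$, we see that
\begin{equation}\label{eqn_up}
\min_{N_j(\tau)}y\ \text{ eventually exceeds any given constant.}
\end{equation}
This applies to all $n$ near $(1,1)/\sqrt2$.

(2) \emph{There are no high hills.} We use a form of Sturm's argument; compare \cite{An}. Assume $\abs{n\cdot\dd_\pm}>C\varepsilon$. The tori have diameter at most $C\omega_0$. So two points whose values of $y$ differ by more than $C\varepsilon$ have a definite order along the neck, and they keep it as long as that difference persists.

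From any point $x$ there is a path running backwards in time to the parabolic boundary, along which $y\geq y(x)-C\varepsilon$. Otherwise the subsolution \eqref{eqn_sub} would have an interior maximum on the part of a superlevel set that can be reached from $x$ by backward paths. Likewise there is a path along which $y\leq y(x)+C\varepsilon$.

Let $x,x'$ lie in the same time slice. Suppose that $y(x)$ is far above the values of $y$ at time $\sigma_j$, and that $y(x')<y(x)-C_1\varepsilon$, with $C_1$ large. The high path from $x$ can only stop on an end with $n\cdot\dd_\pm>0$, say at time $\tau'$. After time $\tau'$ we have $y\geq y(x)-C\varepsilon$ on that end.

If $x'$ lay between $x$ and that end, the low path from $x'$ would be trapped between the end and the high path. This is impossible, because these two meet at time $\tau'$. So that end lies on the opposite side of $x$ from $x'$.

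We conclude that, at levels far above its initial values, $y$ has no hill of height greater than $C_1\varepsilon$. It has a valley of such depth only if $n\cdot\dd_+>0$ and $n\cdot\dd_->0$.

(3) \emph{There are no long flat segments.} Fix independent unit vectors $n_1,n_2$ near $(1,1)/\sqrt2$, and put $y_i=n_i\cdot Y$. By (2) and \eqref{eqn_up}, eventually neither $y_i$ has a hill of height greater than $C_1\varepsilon$ anywhere on the neck. Let $J(\tau)$ be the largest length of a segment of the neck on which both $y_i$ vary by at most $1$.

Let $L$ be large. Take such a segment, and trim $CL$ from each end so that it lies in the neck throughout $[\tau-L,\tau]$. During this time the $y_i$ vary by at most $CL$ on it. As there are no hills, $G$ has oscillation at most $C\varepsilon$ on all but $C(L,\varepsilon)$ of its unit subsegments. On those with small oscillation, $\abs{\Rm}\leq C\varepsilon^{1/2}$ by interpolation and Lemma \ref{lem_G}. By \eqref{eqn_flow}, the length $l$ of the segment therefore satisfies $l'\leq-\frac13l+C(L,\varepsilon)$.

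If $J(\tau)\geq J_0(L,\varepsilon)$, it follows that the length at time $\tau-L$ is at least $\frac12e^{L/3}J(\tau)$. At that time the segment splits into at most $CL$ segments on which both $y_i$ vary by at most $1$, again because there are no hills. For large fixed $L$ we obtain
\begin{equation*}
J(\tau)\leq\max\big(J_0,\tfrac12J(\tau-L)\big).
\end{equation*}
So eventually $J\leq J_0$.

(4) \emph{Passage to the limit.} By \eqref{eqn_up}, $\abs{Y(x_j,\tau_j)}\to\infty$. Passing to a subsequence, the direction of $Y(x_j,\tau_j)$ converges to a unit vector $\dd$. If $n\cdot\dd>0$, then $n\cdot Y\to\infty$ on bounded space-time neighborhoods of $(x_j,\tau_j)$. So (2) applies there whenever $\abs{n\cdot\dd_\pm}>C\varepsilon$.

By Lemma \ref{lem_G}, $G$ converges near $(x_j,\tau_j)$, up to isometries of $\mathcal P$, to the map defining the limit flow. This limit does not depend on $\omega_0$. Let $\omega_0\to0$ along a sequence for which the flats and the vectors $\dd,\dd_\pm$ converge. Then (1) shows that the limit is diagonal, and (3) gives (B). Step (2) gives (A) for all but finitely many directions $n$, and hence for all of them.

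If the limit has the form \eqref{eqn_G}, then $n\cdot Y$ has a valley whenever $n\cdot\dd>0$. By (2), $n\cdot\dd_\pm\geq0$ for all these $n$. So $\dd_+$ and $\dd_-$ are positive multiples of $\dd$.
\end{proof}

\section{Proof of the main theorem and the corollary}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Suppose $M$ is finitely covered by a torus bundle over a circle. Then it has flat, Nil or Sol geometry, and by Lott \cite{L2,L3} the limit is the corresponding homogeneous soliton.

Otherwise we apply Theorem \ref{thm_Bamler}. A limit of type (i) is $\Hyp^3$. A limit of type (ii) is $\Hyp^2\times\Real$, by Theorem \ref{thm_surface}. A limit of type (iii) is on the list by Theorems \ref{thm_neck} and \ref{thm_Liouville}.

It remains to check that these metrics are solitons. The metrics \eqref{eqn_H} give static solutions of \eqref{eqn_curve}. For \eqref{eqn_G}, the function $V=-\lambda\tanh\lambda s$ satisfies
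\begin{equation*}
Y_{ss}=VY_s+\lambda\dd,\qquad V_s=-\tfrac12z^2 .
\end{equation*}
So \eqref{eqn_curve} moves the solution by the flow of $V\partial_s$ and by translations of $Y$. These translations, like the factor $e^{-\tau}$, only rescale $x_1$ and $x_2$. Thus \eqref{eqn_flow} moves each metric by diffeomorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm_main}, it suffices to check the bounds on the list. The Nil soliton has $\sec\in[-\frac14,\frac1{12}]$ and $\Ric\in[-\frac16,\frac16]$. For \eqref{eqn_H} and \eqref{eqn_G}, the curvature operator is diagonal, with
\begin{equation*}
K_{si}=-\alpha_i'-\alpha_i^2,\qquad K_{12}=-\alpha_1\alpha_2 .
\end{equation*}
Since $\abs\alpha^2\leq\frac12$, we have $\abs{K_{12}}\leq\frac14$. For \eqref{eqn_H} we have $K_{si}\in[-\frac12,0]$, $\Ric_{ss}=-\frac12$ and
\begin{equation*}
-\tfrac{1+\sqrt2}4\leq\Ric_{ii}=-\alpha_i(\alpha_1+\alpha_2)\leq\tfrac{\sqrt2-1}4 .
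\end{equation*}

For \eqref{eqn_G}, write $k=1/\sqrt2$, $\beta=\sqrt{k^2-\lambda^2}$, $P=\tanh\lambda s$ and $S=\sech\lambda s$. Then $\alpha_i'=k\lambda\dd_i-\lambda P\alpha_i$, with $\dd_i\geq0$. So $K_{si}\leq\lambda^2/4\leq\frac18$.

In the notation of Lemma \ref{lem_Harnack}, $\alpha_i=kT_i$ and $\abs\kappa=kz\leq k\sqrt{1-T_i^2}$. Since $\kappa\perp T$, this gives $\abs{\alpha_i'}\leq\frac12-\alpha_i^2$. So $K_{si}\geq-\frac12$. Similarly,
\begin{equation*}
-\Ric_{ss}=(\alpha_1+\alpha_2)'+\abs\alpha^2\leq kz+\tfrac12(1-z^2)\leq\tfrac34 .
\end{equation*}

If $\dd=(1,0)$, then
\begin{gather*}
\Ric_{ss}=-k\lambda S^2+\lambda\beta SP-k^2P^2-\beta^2S^2\leq0,\\
\Ric_{11}=-k\lambda S^2-k^2P^2-k\beta SP,\qquad \Ric_{22}=-\beta^2S^2-\beta(k-\lambda)SP .
\end{gather*}
If $\dd=(1,1)/\sqrt2$, then
\begin{equation*}
\Ric_{ss}=-\lambda S^2-\abs\alpha^2\leq0,\qquad \Ric_{ii}=-\tfrac\lambda2-(1-\lambda)\big(\tfrac12P^2\pm k\beta SP\big).
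\end{equation*}
We have $S^2+P^2=1$ and $k-\lambda\leq\beta\leq k$, and both $\abs{SP}-P^2$ and $\abs{SP}-S^2$ are at most $(\sqrt2-1)/2$. Hence every $\Ric_{ii}$ lies in $[-\frac34,\frac{\sqrt2-1}4]$. This proves the four bounds.

Now suppose $M$ has a hyperbolic piece with a cusp, and consider the adjacent neck. At the hyperbolic end $\abs{\nabla\ell}$ is close to $1$, and at the interior minimum of $\ell$ it vanishes. Choose $\tau_j\to\infty$ and points $x_j$ at which $\abs{\nabla\ell}=\cos\frac\pi8$. In the two models of Section \ref{S_Neck}, $\abs{\nabla\ell}$ is either $1$ or at most $k$. So the limit is of type (iii), with $\abs{\alpha_1+\alpha_2}=\cos\frac\pi8$ at the base point. There are three cases.
\begin{itemize}
\item If the limit is \eqref{eqn_H}, its least Ricci curvature is $-\frac{1+\sqrt2}4$.
\item If it is \eqref{eqn_G} with $\dd=(1,1)/\sqrt2$, then $\Ric_{ss}=-\frac12-\lambda+\lambda^2$ at $s=0$.
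\item If it is \eqref{eqn_G} with $\dd=(1,0)$, then $\beta>0$, and $\Ric_{11}<-\frac12$ for large $s$.
\end{itemize}
In each case some Ricci curvature of the limit is less than $-\frac12$.
\end{proof}

\begin{rem}\label{rem_double}
The family \eqref{eqn_G} cannot be omitted. Let $M$ be the double of a one-cusped hyperbolic manifold along its boundary torus. On the neck, $p_+=p_-\in\Hyp^2$. Corollary \ref{cor_max}, applied to the distance from this point, shows that $\alpha_1=\alpha_2$ in every limit along the neck. At the minimum of $\ell$ we get $\alpha=0$. So for every immortal flow on $M$, the limit at these points is the inhomogeneous soliton
\begin{equation*}
ds^2+\cosh^{\sqrt2}(s/\sqrt2)\,(dx_1^2+dx_2^2).
\end{equation*}
\end{rem}

\end{document}
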